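# Extremals of the determinant of the Laplacian in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the round metric on $S^3$ is the global maximizer of the determinant of the Laplacian among conformal metrics of the same volume, with an explicit stability estimate. We also prove that every conformal class on every closed connected three-manifold contains a smooth maximizer. This is a three-dimensional counterpart of the theorems of Onofri and of Osgood, Phillips and Sarnak.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold with Laplacian $\Delta_g\ge0$. Let $\det{}'\Delta_g=e^{-\zeta'(0)}$ be the zeta-regularized product of its nonzero eigenvalues. In dimension three,
$$F(g)=\log\det{}'\Delta_g-\tfrac23\log\operatorname{Vol}(g)$$
is scale invariant. Maximizing $F$ is therefore the same as maximizing the determinant at fixed volume.

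**Previous results.** On surfaces, constant curvature metrics maximize the determinant among conformal metrics of the same area. This is due to Onofri [On] for the sphere and to Osgood, Phillips and Sarnak [OPS] in general. For conformally covariant operators there are global results in dimensions four and six [BCY, CY, Br]. All of these rest on local Polyakov formulas.

In dimension three the conformal variation of $\det{}'\Delta$ is nonlocal, and the best results I know for this problem are local ones.

- Richardson [Ri] characterized the conformally critical metrics and proved that the round $S^3$ is a local maximum in its conformal class.
- Okikiolu [Ok] proved local maximality of the round $S^3$ under all volume-preserving deformations. She also showed that $S^7,S^{11},\dots$ are saddles, even within their conformal classes.

See [MØ] for later local results on related determinants. These works leave open whether the round $S^3$ is a global maximum in its class, and whether other classes contain maximizers. We answer both questions.

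**New results.** On the unit sphere $(S^3,g_S)\subset\mathbb R^4$, with its probability measure, put
$$\|u\|^2=\int\big(u^2+\tfrac43|\nabla u|^2\big),\qquad U_\xi(x)=\frac{(1-|\xi|^2)^{1/2}}{|x-\xi|}\quad(|\xi|<1),$$
$$\mathfrak d(u)=\inf_{c\in\mathbb R,\ |\xi|<1}\frac{\|u-cU_\xi\|^2}{\|u\|^2}.$$
The metrics $U_\xi^4g_S$ are the Möbius pullbacks of $g_S$.

**Theorem A.** *For every smooth $u>0$ on $S^3$,*
$$F(u^4g_S)\le F(g_S)-\tfrac1{100}\,\mathfrak d(u).$$
*In particular, the maximizers of $F$ in $[g_S]$ are exactly the constant multiples of Möbius pullbacks of $g_S$.*

**Theorem B.** *On every conformal class of every closed connected three-manifold, $F$ is bounded above and attains its supremum at a smooth metric.*

The constant $1/100$ is not claimed to be optimal, and uniqueness is not claimed in Theorem B.

**Method.** We start from Polyakov's argument, a version of which is used by Aldana and Rowlett [AR] for planar sectors. One conjugates a conformal family of operators to a fixed Hilbert space. The variation of the determinant is then read off from the constant and logarithmic coefficients of a heat trace weighted by the conformal factor.

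In dimension three those coefficients vanish, as is familiar from [PR]. We use this to replace the conformal factor by a potential, obtaining an exact nonlocal Polyakov formula (§2). Theorem A then follows from a sharp quartic Sobolev inequality (§3).

Theorem B follows the Aubin–Schoen strategy for the Yamabe problem [Sc, LP]. The role of the conformal Laplacian is played by a Schrödinger operator whose Green function has identically zero mass (§§4–6).

All functions are real. We write $\|\cdot\|_p$ for $L^p$ norms and $\|\cdot\|_{HS}$ for the Hilbert–Schmidt norm.

## 2. A Polyakov formula in dimension three

### 2.1. Background operators

Fix a closed connected three-manifold $(M,g_0)$, with distance $d$ and scalar curvature $R$. A *background operator* is a strictly positive operator $A=\Delta+q$ with $q$ smooth.

By Hadamard's construction [Hö, §17.4], its Green function has the following form near the diagonal:
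$$G(x,y)=\frac{\alpha(x,y)}{4\pi d(x,y)}+\beta(x,y).$$
Here $\alpha,\beta$ are smooth and symmetric, and with $v=\exp_x^{-1}y$,
$$\alpha=1+\tfrac1{12}\operatorname{Ric}_x(v,v)+\tfrac12\big(q-\tfrac R6\big)(x)\,d^2+O(d^3).\tag{2.1}$$

The *mass* of $A$ is $m_A(x)=\beta(x,x)$. It satisfies
$$m_A(x)=\int_0^\infty\big(e^{-tA}(x,x)-(4\pi t)^{-3/2}\big)\,dt.\tag{2.2}$$
To see this, subtract $(4\pi d)^{-1}=\int_0^\infty(4\pi t)^{-3/2}e^{-d^2/4t}dt$ from $G=\int_0^\infty e^{-tA}dt$. The difference of the integrands is uniformly $O(t^{-1/2})$ for small $t$, so we may let $y\to x$.

By the Mellin transform, (2.2) is also the value at $s=1$ of the meromorphic continuation of $A^{-s}(x,x)$.

### 2.2. Potentials

Let $\mathcal H=H^1(M)$, with inner product $(f,h)=\int fAh$ and norm $\|\cdot\|$. For smooth $W$, the Birman–Schwinger operator $K_W=A^{-1}W$ is self-adjoint on $\mathcal H$, and
$$(K_Wf,h)=\langle W,fh\rangle,\qquad\|K_W\|_{HS}^2=\iint G(x,y)^2W(x)W(y).$$

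The kernel $G^2$ defines an elliptic pseudodifferential operator of order $-1$. It is nonnegative. It is injective because its null vectors are smooth and $K_W=0$ forces $W=0$. Hence $\|K_W\|_{HS}\asymp\|W\|_{H^{-1/2}}$, and $K_W$ is defined for all $W\in X:=H^{-1/2}(M)$. Dually, multiplication $H^1\times H^1\to H^{1/2}$ is bounded.

If $V_k\rightharpoonup0$ in $X$, then
$$K_{V_k}\to0\ \text{strongly},\qquad\|K_{V_k}S\|_{HS}\to0\ \text{ for every compact }S.\tag{2.3}$$
Indeed, Rellich's theorem gives $V_kf\to0$ in $H^{-1}$ for smooth $f$, which proves the first claim. For the second, approximate $S$ by operators of finite rank.

For $\kappa<1$ put
$$\psi(\kappa)=-\log(1-\kappa)-\kappa=\kappa^2\int_0^1\frac{r\,dr}{1-r\kappa}.$$
The function $\psi(\kappa)/\kappa^2$ is positive and increasing. So every self-adjoint Hilbert–Schmidt operator $T<1$ satisfies
$$\operatorname{Tr}\psi(T)\ge\psi(-\|T\|_{HS}).\tag{2.4}$$
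Thus a bound on $\operatorname{Tr}\psi(T)$ bounds $\|T\|_{HS}$. It also keeps the spectrum of $T$ away from $1$. Moreover $\operatorname{Tr}\psi(T)=-\log\det_2(1-T)$ is smooth in the Hilbert–Schmidt norm [Si, Ch. 9].

Call $W\in X$ *admissible* if the largest eigenvalue of $K_W$ is simple and equal to $1$. Let $u_W$ be a corresponding unit eigenvector, and define
$$K_W'=K_W-u_W\otimes u_W,\qquad J(W)=\operatorname{Tr}\psi(K'_W)-\log\|u_W\|_6^2.$$

### 2.3. The formula

**Proposition 1.** *If $W$ is smooth and $K_W<1$, then*
$$\log\det(A-W)=\log\det A-\int m_AW-\operatorname{Tr}\psi(K_W).\tag{2.5}$$
*If $u>0$ is smooth, then $W=Au/u$ is admissible, $u_W=\pm u/\|u\|$, and*
$$F(u^4g_0)=1+\log\det A-\int m_AW-J(W).\tag{2.6}$$

*Proof.* Let $A_z=A-zW$ for $0\le z\le1$. Then $\partial_z\zeta_{A_z}(s)=s\operatorname{Tr}(WA_z^{-s-1})$, so
$$\partial_z\log\det A_z=-\int m_{A_z}W.$$
The difference $m_{A_z}-m_A$ is the diagonal of the kernel of $A_z^{-1}-A^{-1}$, an operator of order $-4$. Therefore
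$$\int(m_{A_z}-m_A)W=\operatorname{Tr}\big[\big((1-zK_W)^{-1}-1\big)K_W\big]=\partial_z\operatorname{Tr}\psi(zK_W).$$
Integration in $z$ gives (2.5).

Now let $W=Au/u$ and $g=u^4g_0$. By scaling, assume $\|u\|=1$. The operator $H=A-W$ annihilates the positive function $u$. So $H\ge0$ and $\ker H=\mathbb Ru$, which shows that $W$ is admissible.

The unitary map $f\mapsto u^3f$ conjugates $\Delta_g$ to $u^{-2}Hu^{-2}$ on $L^2(g_0)$. Put $\omega=2\log u$ and
$$P_\tau=e^{-\tau\omega}He^{-\tau\omega},\qquad 0\le\tau\le1.$$
Let $\Pi_\tau$ be the orthogonal projection onto $\ker P_\tau=\mathbb Re^{\tau\omega}u$. Duhamel's formula gives
$$\partial_\tau\zeta_{P_\tau}(s)=\frac{2s}{\Gamma(s)}\int_0^\infty t^{s-1}\operatorname{Tr}\big[\omega(e^{-tP_\tau}-\Pi_\tau)\big]\,dt.$$
Each $P_\tau$ is of Laplace type, so the expansion of $\operatorname{Tr}(\omega e^{-tP_\tau})$ contains only the powers $t^{j-3/2}$. It has no constant or logarithmic term. Hence
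$$\partial_\tau\log\det{}'P_\tau=2\operatorname{Tr}(\omega\Pi_\tau)=\partial_\tau\log\int e^{2\tau\omega}u^2,$$
and consequently
$$\frac{\det{}'\Delta_g}{\int u^6}=\frac{\det{}'H}{\int u^2}.\tag{2.7}$$

Apply (2.5) to $zW$ and let $z\uparrow1$. We have $\operatorname{Tr}\psi(zK_W)=\psi(z)+\operatorname{Tr}\psi(zK_W')$. The lowest eigenvalue of $A_z$ is asymptotic to $(1-z)/\int u^2$, and the regularized product of the others tends to $\det{}'H$. Thus
$$\log\frac{\det{}'H}{\int u^2}=1+\log\det A-\int m_AW-\operatorname{Tr}\psi(K_W').$$
Together with (2.7), this proves (2.6). ∎

## 3. The sphere

On $S^3$ take $A=\Delta+\frac34$. Its Green function is $1/(4\pi|x-y|)$, so $m_A=0$. Let $J_*=J(3/4)$. By (2.6), Theorem A follows from the next statement, which we will also need for nonsmooth potentials.

**Theorem 2.** *Every admissible $W\in H^{-1/2}(S^3)$ satisfies $J(W)\ge J_*+\mathfrak d(u_W)/100$.*

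### 3.1. Normalization

In this section we use the probability measure and replace $A,W$ by $\frac43A,\frac43W$. This leaves $K_W$ and $J-J_*$ unchanged, and $\|\cdot\|$ becomes the norm of §1.

Let $E_m$ be the space of spherical harmonics of degree $m-1$. It has dimension $m^2$, and the projection $P_m$ onto it has kernel $m\sin(m\theta)/\sin\theta$, where $\theta$ is the distance. On $E_m$, the operator $\Lambda=\sqrt{\Delta+1}$ acts by $m$, and $A^{-1}$ acts by
$$\kappa_m=\frac3{4m^2-1}.$$
Partial fractions give
$$c_0:=\sum_{m\ge1}m^2\kappa_m^2=\frac{9\pi^2}{64}=1.38791\ldots,\qquad\sum_{m\ge2}\frac{m^2\kappa_m^2}{1-\kappa_m}=\frac7{16}.\tag{3.1}$$

Put $|f|_\pm^2=\langle\Lambda^{\pm1}f,f\rangle$. The kernels of $A^{-1}$ and $\Lambda^{-1}$ are $3\pi/(8|x-y|)$ and $|x-y|^{-2}$. Hence
$$\|K_W\|_{HS}^2=c_0|W|_-^2.\tag{3.2}$$
We use the sharp Hardy–Littlewood–Sobolev inequality [Li] and its dual:
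$$|V|_-\le\|V\|_{3/2},\qquad\|f\|_3\le|f|_+.\tag{3.3}$$
Multiplying the kernel of $\Lambda$ by $x\cdot y=\cos\theta$ shows that
$$\sum_{j=1}^4x_j\Lambda x_j=\Lambda+\Lambda^{-1}.\tag{3.4}$$

A Möbius map $\phi$ acts by $u\mapsto|\phi'|^{1/2}u\circ\phi$ and $W\mapsto|\phi'|^2W\circ\phi$. This action preserves $\|u\|$, $\mathfrak d(u)$, $J(W)$ and the quartic form
$$N(u)=|u^2|_+^2.$$
The orbit of $1$ is $\{U_\xi\}$. For unit $u$ we have $\mathfrak d(u)=1-\max_\xi(u,U_\xi)^2$, which is a Lipschitz function of $u$. The maximum exists because $U_\xi\rightharpoonup0$ as $|\xi|\to1$.

### 3.2. A sharp quartic inequality

**Lemma 3.** *If $\|u\|=1$, then $1-N(u)\ge0.28\min\{\mathfrak d(u),\,0.08\}$.*

*Proof.* Let $N_*=\sup_{\|u\|=1}N(u)$, so that $1\le N_*<\infty$.

*Step 1: expansion at the nearest $U_\xi$.* Put $t=\mathfrak d(u)$. After a Möbius map and a change of sign, $a:=(u,1)=\sqrt{1-t}$. Differentiating $(u,U_\xi)$ at $\xi=0$ gives $u\perp E_2$. So $u=a+v$ with $v\in\bigoplus_{m\ge3}E_m$ and $\|v\|^2=t$, and
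$$N(u)=a^4+a^2\big(4|v|_+^2+2\|v\|_2^2\big)+4a\int v^2\Lambda v+N(v).$$
For $m\ge3$ we have $(4m+2)\kappa_m\le\frac65$ and $m^2\kappa_m\le\frac{27}{35}$. So the bracket is at most $\frac65t$, and $\|\Lambda v\|_2^2\le\frac{27}{35}t$.

Let $P=\sum_{m\ge3}P_m$, and let $k$ be the kernel of $A^{-1}P$. Then $\int k(x,y)^2dy=c_0-\frac{29}{25}<0.228$. Schur's test gives
$$\|PK_hP\|_{HS}^2=\iint k(x,y)^2h(x)h(y)\le0.228\|h\|_2^2.$$
Since $\int hv^2\le t\,\|PK_hP\|_{HS}$ for all $h\in L^2$, we get $\|v^2\|_2^2\le0.228t^2$.

Now use $16\cdot\frac{27}{35}\cdot0.228<1.68^2$ and $1=a^4+2a^2t+t^2$ to obtain
$$N(u)-1\le-0.8\,t(1-t)+1.68\,t^{3/2}(1-t)^{1/2}+(N_*-1)t^2.\tag{3.5}$$

*Step 2: almost local maximizers.* Let $u_k$ be smooth unit vectors with $N(u_k)\to\bar N>0$ and $\mathfrak d(u_k)\to t$. Suppose that, for some fixed $r>0$, we have $N(u)\le N(u_k)+o(1)$ uniformly over unit vectors $u$ with $\|u-u_k\|\le r$. We claim that
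$$t<\tfrac58,\qquad\bar N-1\ge\frac{0.64\,t^2}{1-1.6\,t}.\tag{3.6}$$

We use Hersch's centering [He] and the second-variation argument of Frank and Lieb [FL]. After Möbius maps we may assume $\int x_j\,u_kAu_k=0$, that is, $x_ju_k\perp u_k$, for $j=1,\dots,4$. Hersch's degree argument applies to the signed measure $u_kAu_k\,dx$ because it has total mass one and no atoms.

If $u$ is a unit vector and $f\perp u$, the coefficient of $s^2$ in $N\big((u+sf)/\|u+sf\|\big)$ is
$$4|uf|_+^2+2\langle\Lambda u^2,f^2\rangle-2N(u)\|f\|^2.$$
Take $u=u_k$ and $f=x_ju_k$. The Taylor remainders are uniform in $k$. Adding the values at $\pm s$, and letting $k\to\infty$ and then $s\to0$, shows that this coefficient has nonpositive upper limit.

Sum over $j$. By (3.4) and $\sum_j\|x_ju\|^2=1+4\|u\|_2^2$, we obtain
$$N(u_k)+|u_k^2|_-^2\le2N(u_k)\|u_k\|_2^2+o(1).$$
Along a subsequence, $\|u_k\|_2^2\to1-\delta$. Since $|u^2|_-\ge\|u\|_2^2$, it follows that
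$$\bar N(1-2\delta)\ge(1-\delta)^2.$$
Hence $\delta<\frac12$ and $\bar N-1\ge\delta^2/(1-2\delta)$. Finally, every unit vector satisfies
$$\|u\|_2^2\le(u,1)^2+\tfrac15\big(1-(u,1)^2\big)\le1-\tfrac45\mathfrak d(u).$$
Thus $\delta\ge0.8t$, which proves (3.6).

*Step 3: $N_*=1$.* Apply Step 2 to a maximizing sequence. Suppose $t>0$, and put $y=\sqrt{(1-t)/t}$. Then (3.5) and (3.6) give
$$0.64\,\frac{1-t^2}{1-1.6t}\le1.68y-0.8y^2.$$
The left side increases with $t$ on $(0,\frac58)$.

- If $t\ge\frac15$, the left side exceeds $0.9$, while the right side never exceeds $0.882$.
- If $t\le\frac15$, then $y\ge2$. The right side is at most $0.16$, while the left side is at least $0.64$.

So $t=0$, and (3.5) gives $N_*=1$.

*Step 4: stability.* For $t\le0.08$ we have $0.8(1-t)-1.68\sqrt{t(1-t)}\ge0.28$. So (3.5) proves the lemma when $\mathfrak d(u)\le0.08$.

Now take a smooth maximizing sequence for $N$ on the open subset $\{\mathfrak d>0.08\}$ of the unit sphere, with $\mathfrak d(u_k)\to t$. If $t>0.08$, Step 2 applies and gives $\bar N>1$, contradicting Step 3. So $t=0.08$, and (3.5) gives $\bar N\le1-0.28\cdot0.08$. ∎

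### 3.3. Proof of Theorem 2

Write $K=K_W$, $u=u_W$, $N=N(u)$, $t=\mathfrak d(u)$ and $D=-\log\|u\|_6^2$. By (3.3) and Lemma 3, $\|u\|_6^4\le N\le1$, so $D\ge0$. We have
$$J(W)-J_*=\operatorname{Tr}\psi(K')+D-\Sigma_0,\qquad\Sigma_0=\sum_{m\ge2}m^2\psi(\kappa_m).$$

Define $\chi(\kappa)=\psi(\kappa)-\kappa^2/2$ for $0\le\kappa<1$, and $\chi(\kappa)=0$ for $\kappa<0$. This function is convex and nonnegative. For $\kappa\ge0$ it satisfies $\chi'=\kappa^2/(1-\kappa)$ and $\chi\le\kappa\chi'/3$. By (3.1),
$$\sum_{m\ge2}m^2\kappa_m\chi'(\kappa_m)=\tfrac7{16}-(c_0-1)<\tfrac1{20},\qquad\chi_0:=\sum_{m\ge2}m^2\chi(\kappa_m)<\tfrac1{60}.\tag{3.7}$$
Thus $\Sigma_0=\frac12(c_0-1)+\chi_0<0.211$.

If $\|K'\|_{HS}>\frac56$, then (2.4) gives $\operatorname{Tr}\psi(K')\ge\psi(-\frac56)>0.227$, and the theorem follows. So assume $\|K'\|_{HS}\le\frac56$. On $[-\frac56,0]$ we have $\psi(\kappa)\ge0.32\kappa^2$. Writing $K_-$ for the negative part of $K$, we obtain
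$$\operatorname{Tr}\psi(K')\ge\tfrac12(\|K\|_{HS}^2-1)-0.18\|K_-\|_{HS}^2+\operatorname{Tr}\chi(K').\tag{3.8}$$

*The negative part.* The vector $e=N^{-1/2}\Lambda u^2$ has norm one in $(X,|\cdot|_-)$. Since $\langle W,u^2\rangle=1$, we can write $W=N^{-1/2}e+W^\perp$ with $W^\perp\perp e$. Put $b=\|K_{W^\perp}\|_{HS}$. By (3.2),
$$\|K\|_{HS}^2=c_0/N+b^2.$$
In particular $c_0/N\le1+\frac{25}{36}<1.7$.

Let $V=u^4/\|u\|_6^4$. Then $|V|_-\le1$ by (3.3), and the inner product of $V$ with $e$ is $\gamma=\|u\|_6^2/\sqrt N\in(0,1]$. Hence $|e-\gamma V|_-^2\le1-\gamma^2$.

The number $\|K_-\|_{HS}$ is the distance from $K$ to the cone of nonnegative operators, and $K_V\ge0$. Comparing $K$ with $N^{-1/2}\gamma K_V$ gives
$$\|K_-\|_{HS}^2\le\Big(b+\sqrt{c_0/N}\sqrt{1-\gamma^2}\Big)^2\le2.7\,(b^2+1-\gamma^2).$$
On the other hand,
$$D=-\tfrac12\log N-\tfrac12\log\gamma^2\ge\tfrac12(1-N)+\tfrac12(1-\gamma^2).$$
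Insert these estimates in (3.8). Since $0.18\cdot2.7<\frac12$ and $1/N\ge2-N$, we get
$$J(W)-J_*\ge\frac{c_0+1}2(1-N)+\operatorname{Tr}\chi(K')-\chi_0.$$
As $0.14(c_0+1)>\frac13$, Lemma 3 yields
$$J(W)-J_*\ge\tfrac13\min\{t,0.08\}+\operatorname{Tr}\chi(K')-\chi_0.\tag{3.9}$$

*The case $t\ge0.08$.* The right side of (3.9) is at least $\frac2{75}-\frac1{60}=\frac1{100}\ge\frac t{100}$.

*The case $t<0.08$.* Apply a Möbius map so that $(u,1)^2=1-t$. Then $(K1,1)\ge1-2t$. Let $\{e_{m,j}\}_j$ be an $\mathcal H$-orthonormal basis of $E_m$. The addition theorem gives
$$\sum_j(Ke_{m,j},e_{m,j})=m^2\kappa_m(K1,1).$$
Apply Jensen's inequality, and then the tangent-line inequality for $\chi$ at $\kappa_m$:
$$\operatorname{Tr}\chi(K')\ge\sum_{m\ge2}\sum_j\chi\big((K'e_{m,j},e_{m,j})\big)\ge\chi_0-\sum_{m\ge2}\chi'(\kappa_m)\big(2t\,m^2\kappa_m+\|P_mu\|^2\big).$$
By (3.7) and $\chi'(\kappa_m)\le\chi'(\frac15)=\frac1{20}$, this is at least $\chi_0-\frac3{20}t$. So (3.9) gives $J(W)-J_*\ge(\frac13-\frac3{20})t\ge t/100$.

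This proves Theorem 2, and hence Theorem A. ∎

**Euclidean form.** Return to the normalization of §2. Stereographic projection identifies $\mathcal H$ with $\dot H^1(\mathbb R^3)$ and $X$ with $\dot H^{-1/2}(\mathbb R^3)$, and it preserves $J$. So $J\ge J_*$ for admissible potentials on $\mathbb R^3$ with $A=\Delta$.

The constant potential $3/4$ corresponds to $w(x)=3(1+|x|^2)^{-2}$. Since $w$ is proportional to $u_w^4$, we have $1=\int wu_w^2=\|w\|_{3/2}\|u_w\|_6^2$. Hence
$$J_*=\Sigma_0+\log\|w\|_{3/2}.\tag{3.10}$$

## 4. Regularity and a background of zero mass

Let $(M,g_0)$ and $A$ be arbitrary again. Consider two smooth functionals on open subsets of $X$:

- $I(W)=\langle W,m_A\rangle+\operatorname{Tr}\psi(K_W)$, defined where $K_W<1$;
- $\tilde J(W)=J(W/\lambda)$, defined where the largest eigenvalue $\lambda$ of $K_W$ is positive and simple.

**Lemma 4.** *Every critical point of $I$ or $\tilde J$ is a smooth function.*

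*Proof.* Let $\Phi$ be either functional and $W$ a critical point.

*The Hessian is Fredholm.* We claim that for every sequence $V_k\rightharpoonup0$ in $X$,
$$\Phi''(W)[V_k,V_k]=\|K_{V_k}\|_{HS}^2+o(1).\tag{4.1}$$
For a smooth path $T_s$, and $Q=(1-T_0)^{-1}$, we have
$$\frac{d^2}{ds^2}\Big|_{s=0}\operatorname{Tr}\psi(T_s)=\operatorname{Tr}(Q\dot TQ\dot T)+\operatorname{Tr}\big((Q-1)\ddot T\big).$$
Since $Q-1$ is Hilbert–Schmidt, (2.3) proves (4.1) for $I$.

For $\tilde J$ we may assume $\lambda=1$. Consider the top eigenpair $(\lambda_s,u_s)$ of $K_{W+sV}$. Let $Q^\perp$ be $(1-K_W)^{-1}$ on $u^\perp$ and zero on $u$. Then
$$\dot\lambda=(K_Vu,u),\quad\dot u=Q^\perp K_Vu,\quad\ddot\lambda=2(K_Vu,\dot u),\quad\ddot u=2Q^\perp(K_V-\dot\lambda)\dot u-\|\dot u\|^2u.$$
For $V=V_k$, all four tend to zero by (2.3). Hence $T_s=K_{W+sV_k}/\lambda_s-u_s\otimes u_s$ satisfies $\dot T=K_{V_k}+o(1)$ and $\ddot T=o(1)$ in Hilbert–Schmidt norm. The second derivative of $\log\|u_s\|_6^2$ also tends to zero. This proves (4.1).

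Give $X$ the Hilbert norm $\|K_V\|_{HS}$. By (4.1) and Weyl's criterion, the essential spectrum of $\Phi''(W)$ is $\{1\}$. So $\Phi''(W)$ is Fredholm.

*Smoothness.* We use the parameter trick familiar from Angenent's work on parabolic regularity. Let $\phi_s$, $s\in\mathbb R^n$, be the composition of the time-$s_i$ flows of $n$ arbitrary smooth vector fields. Regard potentials as linear functionals on functions, and push $g_0$, $q$ and $W$ forward by $\phi_s$. This gives functionals $\Phi_s$ with critical points $W_s=(\phi_s)_*W$. The map $s\mapsto W_s$ is continuous into $X$.

The map $(s,V)\mapsto\Phi_s(V)$ is smooth near $(0,W)$. Indeed, the volume form, the mass and the operator $A_s^{-1}:H^{-1}\to H^1$ depend smoothly on $s$. The regularized determinant and a simple eigenpair depend smoothly on a Hilbert–Schmidt operator.

Choose smooth functions $f_1,\dots,f_r$ that separate the points of the finite-dimensional space $\ker\Phi''(W)$. The map
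$$\Psi(s,V)=\big(s,\ \Phi_s'(V),\ \langle V,f_1\rangle,\dots,\langle V,f_r\rangle\big)$$
has injective differential with closed range at $(0,W)$. It therefore has a smooth local left inverse.

Now $\Psi(s,W_s)=\big(s,0,(\langle W,f_i\circ\phi_s\rangle)_i\big)$ is smooth in $s$. Hence $s\mapsto W_s$ is smooth into $X$ near $s=0$. So all iterated Lie derivatives of $W$ lie in $H^{-1/2}$, and $W$ is smooth. ∎

**Proposition 5.** *There is a background operator $A$ with $m_A\equiv0$.*

*Proof.* By (2.2), $m_{\Delta+c}=-\sqrt c/(4\pi)+o(1)$ uniformly as $c\to\infty$. So we can choose $A_1=\Delta+c$ with $m_{A_1}=-f^2$ for a smooth $f>0$.

Form $I$ using $A_1$. On its domain,
$$\langle W,m_{A_1}\rangle=-(K_Wf,f)\ge-\|f\|^2.$$
Thus $I$ is bounded below, and $\operatorname{Tr}\psi(K_{W_k})$ is bounded along a minimizing sequence. That sequence is bounded in $X$, and $K_{W_k}\le1-c'$ for some $c'>0$.

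Pass to a weak limit $W$. By (2.3), $K_W\le1-c'$ and $\psi(K_{W_k})\to\psi(K_W)$ strongly. Fatou's lemma shows that $W$ minimizes $I$, so $W$ is smooth by Lemma 4.

By (2.5), $A=A_1-W$ maximizes the determinant among background operators. Applying (2.5) again, now based at $A$, gives $\int m_AV=0$ for every smooth $V$. ∎

## 5. Compactness below the spherical value

**Proposition 6.** *If the infimum of $J$ over admissible potentials on $M$ is less than $J_*$, then it is attained.*

*Proof.* Let $W_k$ be a minimizing sequence, with operators $K_k$ and eigenvectors $u_k$. By the Sobolev inequality, $\|u_k\|_6\le C$. Hence $\operatorname{Tr}\psi(K_k')\le C$ and $\|u_k\|_6\ge c>0$. It follows that $W_k$ is bounded in $X$ and $K_k'\le1-c$, after decreasing $c$.

We pass to subsequences freely. We first construct:

- a Hilbert space $\mathcal H_\infty$ with a dense subspace $\mathcal D$, and linear maps $T_k:\mathcal D\to\mathcal H$;
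- a potential $W_\infty$, with operator $K_\infty$ on $\mathcal H_\infty$;
- a nonzero vector $u_\infty\in\mathcal H_\infty$.

For $\varphi,\varphi'\in\mathcal D$, these will satisfy
$$\|T_k\varphi\|\to\|\varphi\|,\qquad\|T_k\varphi\|_6\to\|\varphi\|_6,\qquad(u_k,T_k\varphi)\to(u_\infty,\varphi),\tag{5.1}$$
$$\limsup_k\|K_kT_k\varphi-T_k\varphi'\|\le C\|K_\infty\varphi-\varphi'\|.\tag{5.2}$$

*Case 1: $u_k\rightharpoonup u_\infty\ne0$.* Take $\mathcal D=\mathcal H_\infty=\mathcal H$ and $T_k=\mathrm{id}$, and let $W_\infty$ be a weak limit of $W_k$. Then (5.2) follows from (2.3).

*Case 2: $u_k\rightharpoonup0$.* We use the following concentration theorem [Gé]: a bounded sequence in $\dot H^1(\mathbb R^3)$ that does not tend to zero in $L^6$ has a subsequence which, after translations and norm-preserving dilations, has a nonzero weak limit.

Apply it after a partition of unity. In some chart we obtain points $p_k\to p$ and scales $r_k$ such that $r_k^{1/2}u_k(p_k+r_ky)$ converges weakly in $H^1_{loc}$ to a nonzero $u_\infty\in\dot H^1(\mathbb R^3)$. Necessarily $r_k\to0$, because $\|u_k\|_2\to0$. After a linear change of coordinates, $(g_0)_{ij}(p)=\delta_{ij}$.

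Take $\mathcal H_\infty=\dot H^1(\mathbb R^3)$, $\mathcal D=C_c^\infty$ and
$$T_k\varphi(x)=r_k^{-1/2}\varphi\big((x-p_k)/r_k\big).$$
Then (5.1) holds. Define rescaled potentials by
$$\langle\tilde W_k,f\rangle=\big\langle W_k,\ r_k^{-1}f\big((\cdot-p_k)/r_k\big)\big\rangle.$$
By scaling, $|\langle\tilde W_k,f\rangle|\le C\|f\|_{\dot H^{1/2}}$ for $f$ supported in a ball of radius $c/r_k$ about the origin. By Rellich's theorem, $\tilde W_k$ converges strongly in $H^{-1}_{loc}$ to some $W_\infty\in\dot H^{-1/2}(\mathbb R^3)$.

Let $\eta$ be a cutoff in the chart that equals $1$ near $p$. For a unit vector $h\in\mathcal H$, the function $\tilde h(y)=r_k^{1/2}(\eta h)(p_k+r_ky)$ has $\dot H^1$ norm at most $C$. Uniformly in $h$,
$$(K_kT_k\varphi-T_k\varphi',h)=\langle\tilde W_k,\varphi\tilde h\rangle-\int\nabla\varphi'\cdot\nabla\tilde h+o(1)=(K_\infty\varphi-\varphi',\tilde h)+o(1).$$
This proves (5.2).

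*Passage to the limit in both cases.* Write $f_k\leadsto f$ if for every $\varepsilon>0$ there is $\varphi\in\mathcal D$ with
$$\|f-\varphi\|<\varepsilon,\qquad\limsup_k\|f_k-T_k\varphi\|<\varepsilon.$$
Every $f\in\mathcal H_\infty$ is such a limit. By (5.1), inner products and $L^6$ norms pass to the limit.

By (5.2), $f_k\leadsto f$ implies $K_kf_k\leadsto K_\infty f$. Polynomial approximation then gives $\rho(K_k)f_k\leadsto\rho(K_\infty)f$ for every continuous function $\rho$.

Choose $\rho$ with $\rho(1)=1$ and $\rho=0$ on $(-\infty,1-c]$. Then $\rho(K_k)T_k\varphi=(u_k,T_k\varphi)u_k$. Taking $\varphi$ with $(u_\infty,\varphi)\ne0$, we see that $u_k$ has a limit in the sense of $\leadsto$. By (5.1), this limit is $u_\infty$. Consequently
$$\|u_\infty\|=1,\qquad K_\infty u_\infty=u_\infty,\qquad\|u_k\|_6\to\|u_\infty\|_6.$$

Also $K_k'f_k\leadsto K'_\infty f$, where $K'_\infty=K_\infty-u_\infty\otimes u_\infty$. So $K_\infty'\le1-c$, and $W_\infty$ is admissible. Furthermore $(\psi(K_k')f_k,f_k)\to(\psi(K'_\infty)f,f)$. Applying this to finite orthonormal families, and using $\psi\ge0$, gives
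$$J(W_\infty)\le\liminf_kJ(W_k)<J_*.$$
In Case 2 this contradicts the Euclidean form of Theorem 2. So Case 1 holds, and $W_\infty$ is a minimizer. ∎

## 6. Proof of Theorem B

By Theorem A, we may assume that $M$ is not conformally diffeomorphic to the round sphere. Take $A$ from Proposition 5 and write
$$A=Y+\sigma,\qquad Y=\Delta+R/8.$$

### 6.1. The function $\sigma$ is positive somewhere

We use the positive mass theorem in the following form [SY, Sc, LP]: if $Y>0$ on a closed connected three-manifold that is not conformally the round sphere, then $m_Y>0$ everywhere.

Suppose $\sigma\le0$. Then $Y\ge A>0$, and both Green functions are positive. So $A^{-1}-Y^{-1}=A^{-1}(-\sigma)Y^{-1}$ has a nonnegative kernel. This gives $m_Y\le m_A=0$, a contradiction. Hence $\sigma(p)>0$ at some point $p$.

If $g_0$ is replaced by $f^4g_0$, replace $A$ by $f^{-5}Af$. Then $\sigma$ becomes $f^{-4}\sigma$ and $G$ becomes $G/(f(x)f(y))$. The distance becomes $f(x)f(y)\,d\,(1+O(d^2))$, so the mass remains zero.

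We may therefore assume $\operatorname{Ric}(p)=0$, which can be arranged by prescribing the Hessian of $f$ at $p$. In dimension three the whole curvature tensor then vanishes at $p$. Normal coordinates on a small ball $\{|x|<r_0\}$ satisfy $g_{ij}=\delta_{ij}+O(|x|^3)$.

The function $\beta$ is symmetric and vanishes on the diagonal, so $\beta=O(d^2)$. Thus (2.1) gives
$$G(x,y)=\frac1{4\pi|x-y|}\Big(1+\tfrac12\sigma(p)|x-y|^2+O\big((|x|+|y|)^3\big)\Big).\tag{6.1}$$

### 6.2. Test potentials

Let $w_\varepsilon=w\,\mathbf 1_{\{|x|<r_0/\varepsilon\}}$. Define $W_\varepsilon\in L^\infty(M)$ by
$$W_\varepsilon\,dv_{g_0}=\varepsilon^{-2}w_\varepsilon(x/\varepsilon)\,dx.$$
Then $\|W_\varepsilon\|_{3/2}=\|w\|_{3/2}+O(\varepsilon^3|\log\varepsilon|)$.

The nonzero eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $K_{W_\varepsilon}$ are those of the operator on $L^2(\mathbb R^3)$ with kernel
$$B_\varepsilon(x,y)=w_\varepsilon(x)^{1/2}\,\varepsilon G(\varepsilon x,\varepsilon y)\,w_\varepsilon(y)^{1/2}.$$
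Let $B_0(x,y)=w(x)^{1/2}w(y)^{1/2}/(4\pi|x-y|)$. By (6.1), $B_\varepsilon(x,y)=B_0(x,y)(1+e_\varepsilon(x,y))$, where on all of $\mathbb R^3\times\mathbb R^3$
$$|e_\varepsilon|\le C\min\{1,\ \varepsilon^2(|x|^2+|y|^2)\},\qquad\varepsilon^{-2}e_\varepsilon\to\tfrac12\sigma(p)|x-y|^2\ \text{ pointwise}.\tag{6.2}$$
Since $\int B_0(x,y)^2dy\le C(1+|x|)^{-6}$, this implies
$$\|B_\varepsilon-B_0\|_{HS}^2=O(\varepsilon^3).$$

Stereographic projection identifies $B_0$ with $\sum_m\kappa_mP_m$. So $\lambda_1$ is simple for small $\varepsilon$, and
$$S(B)=\sum_{i\ge2}\psi(\lambda_i/\lambda_1)-\log\lambda_1$$
is a smooth function of a self-adjoint Hilbert–Schmidt operator $B$ near $B_0$. We have $S(B_0)=\Sigma_0$. By (3.1), the gradient of $S$ at $B_0$ is
$$\Gamma=\sum_{m\ge2}\frac{\kappa_m}{1-\kappa_m}P_m-\Big(1+\frac7{16}\Big)P_1.$$

The unit top eigenvector $u$ of $K_{W_\varepsilon}$ satisfies $\lambda_1=\int W_\varepsilon u^2\le\|W_\varepsilon\|_{3/2}\|u\|_6^2$. With (3.10) and Taylor's theorem, this gives
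$$J(W_\varepsilon/\lambda_1)\le S(B_\varepsilon)+\log\|W_\varepsilon\|_{3/2}=J_*+\operatorname{Tr}\big(\Gamma(B_\varepsilon-B_0)\big)+o(\varepsilon^2).\tag{6.3}$$

### 6.3. The coefficient of $\varepsilon^2$

We compute the trace on $S^3$ with its probability measure. Let $\xi,\eta$ correspond to $x,y$, let $\theta$ be their distance, and let $\nu$ be the pole of the projection. Then
$$B_0=\frac{3\pi}{8|\xi-\eta|},\qquad|x|\le\frac2{|\xi-\nu|},\qquad|x-y|^2=\frac{4|\xi-\eta|^2}{|\xi-\nu|^2|\eta-\nu|^2}.$$
We have $\kappa_m/(1-\kappa_m)=3/(4(m^2-1))$ and
$$\sum_{m\ge2}\frac{m\sin m\theta}{(m^2-1)\sin\theta}=\tfrac12(\pi-\theta)\cot\theta-\tfrac14.$$
So the kernel of $\Gamma$ is
$$\Gamma(\theta)=\tfrac38(\pi-\theta)\cot\theta-\tfrac{13}8.$$

By (6.2), $\varepsilon^{-2}|\Gamma B_0e_\varepsilon|$ is bounded by the integrable function $C|\xi-\eta|^{-2}(|\xi-\nu|^{-2}+|\eta-\nu|^{-2})$. Dominated convergence gives
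$$L:=\lim_{\varepsilon\to0}\varepsilon^{-2}\operatorname{Tr}\big(\Gamma(B_\varepsilon-B_0)\big)=\frac{3\pi}4\sigma(p)\iint\frac{\Gamma(\theta)\,|\xi-\eta|}{|\xi-\nu|^2|\eta-\nu|^2}\,d\xi\,d\eta.$$

The integral does not depend on $\nu$, so we may average over $\nu$. This replaces $|\xi-\nu|^{-2}|\eta-\nu|^{-2}$ by the kernel of $\Lambda^{-2}$, which is $(\pi-\theta)/(2\sin\theta)$. The distance $\theta$ has density $\frac2\pi\sin^2\theta$, and $|\xi-\eta|=2\sin\frac\theta2$. Therefore
$$L=\tfrac32\sigma(p)\int_0^\pi\Gamma(\theta)(\pi-\theta)\sin\theta\,\sin\tfrac\theta2\,d\theta.$$
Elementary integration gives
$$\int_0^\pi(\pi-\theta)^2\cos\theta\,\sin\tfrac\theta2\,d\theta=\frac{208}{27}-\frac{2\pi^2}3,\qquad\int_0^\pi(\pi-\theta)\sin\theta\,\sin\tfrac\theta2\,d\theta=\frac{16}9.$$
Hence
$$L=\tfrac32\sigma(p)\Big(\frac{26}9-\frac{\pi^2}4-\frac{26}9\Big)=-\frac{3\pi^2}8\sigma(p)<0.$$

### 6.4. Conclusion

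By (6.3), $\inf J<J_*$. Proposition 6 provides a minimizer $W$. It is a critical point of $\tilde J$, so it is smooth by Lemma 4.

The function $u_W$ is a ground state of the nonnegative operator $A-W$. It is therefore smooth and, after a change of sign, strictly positive. Since $m_A=0$, formula (2.6) gives, for every smooth $u>0$,
$$F(u^4g_0)=1+\log\det A-J(Au/u)\le1+\log\det A-J(W)=F(u_W^4g_0).$$
So $u_W^4g_0$ maximizes $F$ in its conformal class. ∎
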